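\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\Cp{\mathbb C_p}\def\bG{\mathbb G}\def\bB{\mathbb B}
\def\fo{\mathfrak o}\def\fa{\mathfrak a}\def\fb{\mathfrak b}
\def\fm{\mathfrak m}\def\fq{\mathfrak q}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\bN{\mathbf N}\def\bc{\mathbf c}
\def\wh#1{\widehat{#1}}\def\ol#1{\overline{#1}}
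\def\pair#1{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\EK}{EK}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\def\eu{\mathrm{eu}}\def\alg{\mathrm{alg}}\def\lc{\mathrm{lc}}

\begin{document}
\title[The $p$-adic Beilinson conjecture]{On the $p$-adic Beilinson conjecture for totally imaginary fields at ordinary and supersingular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the $p$-adic Beilinson formula for Dedekind zeta functions of totally imaginary fields of arbitrary degree. For every $n\geq 2$, a non-critical value of the $p$-adic $L$-function is shown to be a determinant of $p$-adic regulators on $K_{2n-1}$, multiplied by explicit factors and by the rational number of Borel's theorem. If the field contains a CM field, then the formula holds for every CM type and every prime $p$, with no ordinarity hypothesis. If it does not, then we obtain the $p$-adic $L$-function and the formula, for a set of primes of positive density, from formal lifts of supersingular abelian varieties.
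\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\setcounter{section}{-1}

\section{Introduction}

\subsection{Introduction}

In \cite{BKT}, Bannai, Kobayashi and Tsuji showed that the $p$-adic polylogarithm of a CM elliptic curve specializes to negative moments of the distribution interpolating Eisenstein-Kronecker numbers. These moments are non-critical $p$-adic $L$-values of an imaginary quadratic field. Their theorem is therefore evidence for the $p$-adic Beilinson conjecture of Perrin-Riou \cite{PR}, and it is notable for including the supersingular primes. The purpose of this paper is to prove a formula of this kind, again including the supersingular primes, for totally imaginary fields of any degree.

For motives of rank one, the published cases of the conjecture concern Dirichlet characters (\cite{Col}, \cite{Gr}) and Hecke characters of imaginary quadratic fields (\cite{CdS}, \cite{BKi}). They all rest on explicit motivic elements, obtained from polylogarithms. No such elements are available for a general number field $F$. The $p$-adic regulator is then the determinant of a matrix whose entries are individually unknown; see \cite{BBJR} for the conjecture and for numerical evidence in the totally real case. On the analytic side, $p$-adic $L$-functions were constructed at ordinary primes by Katz \cite{Ka} for CM fields and by Kings and Sprang \cite{KS1} for their extensions, and at non-ordinary primes only recently \cite{KS2}.

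Over $\C$, Borel \cite{Bo2} avoided explicit elements by computing the volume of an arithmetic quotient. We carry out a $p$-adic version of this computation. Let $[F:\Q]=2d$, and let $A$ be a formal abelian scheme of dimension $d$ with multiplication by $F$. We show that the product of $d$ of the $p$-adic Borel classes of $\GL_n$ is obtained from the Euler class of the formal group of $A^n$. The Eisenstein-Kronecker class of $A^n$ trivializes this Euler class on an arithmetic group, and its values at the cusps are $p$-adic Eisenstein-Kronecker numbers of $A$. Summing over the cusps gives our main result, Theorem \ref{thm: main}.

No polarization is used, so $A$ need not be algebraizable. Every totally imaginary field acts on a power of some supersingular elliptic curve. The supersingular case thus gives access to fields which contain no CM field, and which have no critical Hecke $L$-values at all.

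In the appendix, we compute the corresponding sum over the cusps for the real Borel classes. The same rational relation among the cusps governs both computations. This is the reason why the same rational number occurs in the complex and the $p$-adic formulas.

\tableofcontents

\subsection{Overview}

The paper is organized as follows. We fix a totally imaginary field $F$ of degree $2d$ with ring of integers $\fo$, and a prime $p$. In \S1, we call a set $\Sigma$ of $d$ embeddings $F\to\Cp$ \emph{admissible} if it is the type of a formal abelian scheme with multiplication by $\fo$. We show that $\Sigma$ is admissible in each of the following cases.
\begin{enumerate}
\item $\Sigma$ is induced from a CM type of a CM subfield of $F$. Here $p$ is arbitrary.
\item $\Sigma$ contains exactly half of the embeddings of $F_v$, for every $v\mid p$.
\end{enumerate}
The second case occurs whenever $p$ is unramified and its Frobenius in the Galois closure of $F$ is a complex conjugation. Hence it occurs, for every $F$, for a set of primes of positive density. We then construct the Eisenstein-Kronecker classes and calculate their restrictions to parabolic subgroups.

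In \S2, we use these classes to define the $p$-adic $L$-function $L_{p,\Sigma}(\chi)$, following \cite{BKT} and \cite{KS2}, and we prove its interpolation property. In case (1) it interpolates critical Hecke $L$-values $L(\chi,0)$. If $\bN$ denotes the norm, then $L_{p,\Sigma}(\bN^{n-1})$ lies outside the range of interpolation. It is the counterpart of the leading coefficient $\zeta_F^*(1-n)$ of the Dedekind zeta function at $s=1-n$.

In \S3, we turn to the regulators. For $n\geq2$, the group $K_{2n-1}(F)$ has rank $d$. Let $R_\infty$ be the determinant of the real Borel regulator on a basis, so that $\zeta_F^*(1-n)/R_\infty\in\Q^\times$. Let $R_{p,\Sigma}$ be the determinant, on the same basis, of the $p$-adic regulators attached to the embeddings in $\Sigma$. We relate $R_{p,\Sigma}$ to the Euler class.

In \S4, we prove the main result. Let $\Sigma_p$ be the set of primes of $F$ induced by $\Sigma$, and let $\Delta\in\Cp$ be the square root of the discriminant fixed in \S\ref{ss: cm}.

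\begin{theorem}[=Theorem \ref{thm: main}]
For every admissible $\Sigma$ and every integer $n\geq2$, we have
$$
L_{p,\Sigma}(\bN^{n-1})=\pm\,\frac{\prod_{v\in\Sigma_p}(1-\bN v^{-n})}{(n-1)!^{\,d}\,\Delta^{n-1}}\cdot\frac{\zeta_F^*(1-n)}{R_\infty}\cdot R_{p,\Sigma},
$$
with a sign depending only on $n$ and $d$.
\end{theorem}

The prime $p$ may be ramified or equal to $2$, and no non-vanishing of $p$-adic regulators is assumed. For example, the theorem applies with $p=2$ to the field defined by $X^4+X+1$, which has no CM subfield. For CM fields we also obtain the following.

\begin{corollary}[see Corollary \ref{cor: nonzero}]
Let $F$ be a CM field, $\Sigma$ any CM type and $p$ any prime. Then both sides of the above formula are non-zero for all but finitely many $n$.
\end{corollary}

We do not determine the sign, and we do not prove the non-vanishing for an individual $n$. Nor do we treat twists by non-trivial ray class characters, for which the complex conjecture is itself open.

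\subsection{Acknowledgment}

Several ideas are borrowed from earlier work. The equivariant Eisenstein-Kronecker classes are due to Kings and Sprang \cite{KS1}, and the use of trace operators to characterize such classes appears for example in \cite{SV}. Non-algebraizable CM lifts appear in \cite{CCO}. Huber and Kings \cite{HK2} proposed to combine Borel's volume argument with $p$-adic Borel classes. Our Proposition \ref{pro: euler} is a higher rank form of the local calculation behind Colmez's residue formula \cite{Cz}, and the cocycle used there is essentially that of Sczech \cite{Sc}. The passage from $\SL_{n-1}$ to $\SL_n$ goes back to Minkowski and Siegel. For the extension of invariant forms to a bordification, compare Brown \cite{Br}.

\section{Eisenstein-Kronecker classes on formal abelian schemes}

\subsection{Formal abelian schemes with complex multiplication}\label{ss: cm}

We first introduce the objects which replace the CM elliptic curve. Let $J=\Hom(F,\Cp)$.

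\begin{definition}
A subset $\Sigma\subset J$ is \emph{admissible} if there exists a formal abelian scheme $\cA$ of relative dimension $d$, over the ring of integers of a complete discretely valued subfield of $\Cp$, with an action of $\fo$ whose characters on $\Lie\cA\otimes\Cp$ are the elements of $\Sigma$.
\end{definition}

\begin{proposition}
The set $\Sigma$ is admissible if it is induced from a CM type of a CM subfield, or if it contains exactly half of the embeddings of $F_v$ for every $v\mid p$.
\end{proposition}

\begin{proof}
In the first case, there is an abelian variety over a number field with multiplication by $\fo$ and of type $\Sigma$, and it has potentially good reduction.

In the second case, let $E$ be a supersingular elliptic curve over $\ol{\mathbb F}_p$. The local degrees of $F$ at $p$ and $\infty$ are even, so $F$ splits the quaternion algebra $\mathrm{End}(E)\otimes\Q$. Hence $F$ embeds in $\mathrm{End}(E^d)\otimes\Q$. By \cite{CCO} \S3.7, every set of embeddings of $F_v$ is the type of a $p$-divisible group of height $[F_v:\Q_p]$ with an action of $\fo_v$, over the integers of a finite extension of $\Q_p$. Let $\cG$ be the product of these groups for the type $\Sigma$, with residue field extended to $\ol{\mathbb F}_p$. Each factor has isoclinic reduction, since $F_v$ is a field, and the slope is $1/2$. Thus the special fiber of $\cG$ is isogenous to $E^d[p^\infty]$. By the Skolem-Noether theorem, there is a quasi-isogeny commuting with $F\otimes\Q_p$. Together with an $\fo$-stable lattice in the rational prime-to-$p$ Tate module, it defines an abelian variety with an action of $\fo$ whose $p$-divisible group is the special fiber of $\cG$. The theorem of Serre and Tate now gives $\cA$.
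\end{proof}

In what follows, we fix $\Sigma$ and $\cA$. We denote by $A$ the rigid analytic generic fiber of $\cA$ over $\Cp$, and by $\wh A$ the residue polydisc of the origin. The characteristic polynomial of an element of $\fo$ on the crystalline cohomology of the special fiber is its field polynomial. Hence $H^1_{\mathrm{dR}}(A)$ is free of rank one over $F\otimes\Cp$, and the characters of $H^1(A,\cO)$ are the elements of $\Sigma^c:=J\setminus\Sigma$. The Tate module of $\cA[v^\infty]$ has rank one over $\fo_v$, so this group is connected if $v\in\Sigma_p$ and \'etale otherwise. It follows that $T:=\Hom(\wh A,\wh\bG_m)$ is free of rank one over $\fo_\Sigma:=\prod_{v\in\Sigma_p}\fo_v$.

We fix orderings $\Sigma=\{\sigma_1,\dots,\sigma_d\}$ and $\Sigma^c=\{\tau_1,\dots,\tau_d\}$, and an isomorphism $(\iota_1,\dots,\iota_d):F\otimes\R\cong\C^d$. The latter orients $\fo\otimes\R$, and the map $(\log|\iota_j|)_{j<d}$ orients $\fo^\times\otimes\R$. We let $\Delta$ be the determinant of $(\sigma_1,\dots,\sigma_d,\tau_1,\dots,\tau_d)$ on an oriented basis of $\fo$. \emph{Throughout the paper, $\pm$ denotes a sign depending only on $d$ and on the ranks of the lattices involved.}

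\subsection{The logarithm sheaf}

By a \emph{lattice} we mean a finitely generated $\fo$-submodule $M\subset F^r$ of rank $r$. We write $\vol(M)=[\fo^r:M]\in\Q_{>0}$ for the generalized index. Then $A_M:=M\otimes_\fo A$ is smooth and proper of dimension $g=rd$. Its coherent cohomology is finite dimensional and satisfies Serre duality \cite{vdP}, and $H^\bullet(A_M,\cO)$ is the exterior algebra on $H_M:=H^1(A_M,\cO)$. We normalize $\tr:H^g(A_M,\Omega^g)\cong\Cp$ so that the class of a point has trace one.

Let
$$
0\to\cO\to\cE_M\to H_M\otimes\cO\to0
$$
be the universal extension, rigidified at the origin. It is the sheaf of fiberwise affine functions on the universal vector extension $A_M^\natural$. An $F$-linear map $\gamma$ with $\gamma M\subset M'$ induces maps $\gamma:A_M\to A_{M'}$ and $\gamma^*\cE_{M'}\to\cE_M$. The second is an isomorphism if the first is an isogeny.

\begin{definition}
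For $k\geq0$, we let $\cR^k=\Sym^k\cE_M$, and we define the $k$-th \emph{logarithm sheaf} $\cL^k$ to be the dual of $\cR^k$.
\end{definition}

The sheaf $\cL^k$ has a filtration with graded pieces $(\Sym^iH_M)^\vee\otimes\cO$ for $0\leq i\leq k$, and it projects to $\cL^0=\cO$.

We next choose coordinates. Fix a generator of $T$, and write its logarithm as $\sum_{\sigma\in\Sigma}z_\sigma$, where $z_\sigma$ is a $\sigma$-eigenfunction. By the Hodge-Tate decomposition, the $dz_\sigma$ form a basis of the invariant differentials. We choose an eigenbasis $(\eta_\tau)_{\tau\in\Sigma^c}$ of $H^1(A,\cO)$ such that $\eta_{\tau_1}\cdots\eta_{\tau_d}\,dz$ has trace one, where $dz=dz_{\sigma_1}\cdots dz_{\sigma_d}$. On $A_M$ we obtain $z_{i\sigma}$ and $\eta_{i\tau}$ for $1\leq i\leq r$. Since pull-back by an isogeny multiplies the trace by the degree, we have
\begin{equation}\label{eq: trace}
\tr\Bigl(\prod_{i,\tau}\eta_{i\tau}\prod_{i,\sigma}dz_{i\sigma}\Bigr)=\pm\vol(M).
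\end{equation}

As $\Sigma$ and $\Sigma^c$ are disjoint, $\eta_{i\tau}$ lifts uniquely to a $\tau$-eigenvector in $H^1_{\mathrm{dR}}(A_M)=(\Lie A_M^\natural)^\vee$. Composing this with the logarithm of $A_M^\natural$, we obtain a section $y_{i\tau}$ of $\cE_M$ over $\wh A_M$ which lifts $\eta_{i\tau}$. Thus $\cR^k|_{\wh A_M}$ is the sheaf of polynomials of degree $\leq k$ in the $y_{i\tau}$. For $\gamma=(\gamma_{ij})$ as above, we have
\begin{equation}\label{eq: linear}
\gamma^*z_{i\sigma}=\sum_j\sigma(\gamma_{ij})z_{j\sigma},\qquad
\gamma^*y_{i\tau}=\sum_j\tau(\gamma_{ij})y_{j\tau}.
\end{equation}

\subsection{Eisenstein-Kronecker classes}

Let $X=A_M$. Let $M_1\subsetneq M$ be a direct summand, possibly zero, and let $B=M_1\otimes_\fo A$ and $m=\dim B$. Let $Y\subset X$ be a non-empty finite union of translates of $B$ by torsion points, with ideal sheaf $\cI_Y$. Suppose that a group $\Gamma$ acts $\fo$-linearly on $M$ and preserves $Y$. We put
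$$
\mathsf K(Y,k)=R\Hom_{\cO_X}(\cI_Y,\Omega^g\otimes\cL^k),
$$
regarded as an object of the derived category of $\Gamma$-modules. There is a triangle
\begin{equation}\label{eq: triangle}
R\Gamma(Y,\Omega_Y^m\otimes\cL^k)[m-g]\to R\Gamma(X,\Omega^g\otimes\cL^k)\to\mathsf K(Y,k)\to.
\end{equation}
Its boundary map, the projection $\cL^k\to\cO$ and the traces on the components of $Y$ define a residue map $\res:H^{g-1}(\Gamma,\mathsf K(Y,k))\to\Cp^{\pi_0(Y)}$.

Let $a>1$ be congruent to $1$ modulo a sufficiently divisible integer, so that $[a]$ preserves each component of $Y$. The inclusion $[a]^*\cI_Y\subset\cI_Y$, the isomorphism $[a]^*(\Omega^g\otimes\cL^k)\cong\Omega^g\otimes\cL^k$ and the trace for the finite \'etale map $[a]$ define an endomorphism $\Tr_a$ of \eqref{eq: triangle}. These endomorphisms commute with each other and with $\Gamma$, and they preserve residues.

\begin{proposition}\label{pro: EK}
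Let $f$ be a $\Gamma$-invariant function on $\pi_0(Y)$ with sum zero. Then there exists a unique class
$$
\EK^k(f)\in H^{g-1}(\Gamma,\mathsf K(Y,k))
$$
with residue $f$ which is fixed by $\Tr_a$. It is independent of $a$.
\end{proposition}

\begin{proof}
Consider the $i$-th graded piece of $\cL^k$. On its contribution to $H^j(X,\Omega^g\otimes\cL^k)$, the pull-back $[a]^*$ acts by $a^{j+g-i}$. As $\Tr_a\circ[a]^*=a^{2g}$, the trace acts by $a^{g-j+i}$. In the same way, it acts by $a^{m-j+i}$ on the contribution to $H^j(Y,\Omega_Y^m\otimes\cL^k)$. Hence the generalized eigenspaces for the eigenvalue $1$ in the cohomology of the first two terms of \eqref{eq: triangle} are $\Cp^{\pi_0(Y)}$ and $\Cp$. Both lie in degree $g$, and the map between them is the sum.

The eigenvalue $1$ therefore occurs in $H^j(\mathsf K(Y,k))$ only for $j=g-1$, where $\res$ identifies the generalized eigenspace with the functions of sum zero. The hypercohomology spectral sequence has finitely many rows, each annihilated by a non-zero polynomial in $\Tr_a$. Taking generalized eigenspaces in it gives existence and uniqueness. Any other $\Tr_{a'}$ preserves the two defining properties, so it fixes the class.
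\end{proof}

By uniqueness, $\EK^k(f)$ is compatible with change of $\Gamma$ and of $k$. It is compatible with enlarging $Y$, where $f$ is pushed forward to the new set of components. When $B=0$ and $\varphi$ is an isogeny, we have
\begin{equation}\label{eq: functorial}
\varphi^*\EK^k(f)=\EK^k(\varphi^*f),\qquad \Tr_\varphi\EK^k(f)=\EK^k(\varphi_*f),
\end{equation}
since $\varphi^*$ and $\Tr_\varphi$ commute with $\Tr_a$ for $a$ prime to $\deg\varphi$.

\subsection{Restriction to parabolic subgroups}

Write $M=M_1\oplus M_2$, and let $\pi:X\to X_2=A_{M_2}$ be the projection. Suppose that $\Gamma$ preserves $M_1$. Then it acts on $M_2=M/M_1$, and we have an equivariant extension
\begin{equation}\label{eq: relative}
0\to\pi^*\cE_{M_2}\to\cE_M\to H_{M_1}\otimes\cO\to0.
\end{equation}
Let $\epsilon$ be its class in the equivariant cohomology $H^1_\Gamma(X,\pi^*\cE_{M_2}\otimes H_{M_1}^\vee)$. Serre duality on $B$ identifies $\bigwedge^mH_{M_1}^\vee\otimes\cO$ with $\Omega^m_{X/X_2}$. We let
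$$
\xi=\epsilon^m/m!\in H^m_\Gamma(X,\pi^*\cR^m\otimes\Omega^m_{X/X_2}).
$$

\begin{proposition}\label{pro: parabolic}
Let $f$ be a $\Gamma$-invariant function of sum zero on a finite $\Gamma$-stable set $D$ of torsion points, and let $Y=\pi^{-1}\pi(D)$. Then we have
$$
\EK^0(f)=\pm\,\xi\cdot\pi^*\EK^m(\pi_*f)
$$
in $H^{g-1}(\Gamma,\mathsf K(Y,0))$. Here the product is formed with the pairing $\cR^m\otimes\cL^m\to\cO$.
\end{proposition}

\begin{proof}
The left hand side has residue $\pi_*f$ and is fixed by $\Tr_a$. We check these properties for the right hand side. If we forget $\Gamma$, then $X=B\times X_2$, and $\pm\xi$ is the pull-back of the class of trace one in $H^m(B,\Omega^m)$. This gives the residue.

The isomorphism $[a]^*\cE_M\cong\cE_M$ respects \eqref{eq: relative} and is multiplication by $a$ on $H_{M_1}$. Since $[a]^*$ multiplies invariant relative $m$-forms by $a^m$, we obtain $[a]^*\xi=a^{2m}\xi$. Moreover, $[a]$ factors equivariantly as an isogeny of degree $2m$-th power of $a$ over $X_2$, followed by the base change of $[a]:X_2\to X_2$. Hence $\Tr_a\pi^*=a^{2m}\pi^*\Tr_a$. For $e=\EK^m(\pi_*f)$, the projection formula now gives
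$$
\Tr_a(\xi\cdot\pi^*e)=a^{-2m}\,\xi\cdot\Tr_a\pi^*e=\xi\cdot\pi^*e.
$$
We conclude by Proposition \ref{pro: EK}.
\end{proof}

\section{$p$-adic Eisenstein-Kronecker numbers}

In this section, we attach distributions to the classes of \S1 and use them to define the $p$-adic $L$-function.

\subsection{Review of $p$-adic Fourier theory}

Let $\fo_{(p)}=\fo\otimes\Z_{(p)}$. We say that a lattice $M\subset F^r$ is \emph{prime to $p$} if $M\otimes\Z_{(p)}=\fo_{(p)}^r$. In this case $\wh A_M=\wh A^r$. Using our generator of $T$, we regard a row vector $x\in\fo_\Sigma^r$ as a character $s\mapsto x(s)$ of $\wh A^r$. Its logarithm is $\sum x_{i\sigma}z_{i\sigma}(s)$, where $x_{i\sigma}=\sigma(x_i)$. A function on an open subset of $\fo_\Sigma^r$ is \emph{$\Sigma$-analytic} if it is locally a convergent power series in the $x_{i\sigma}$. The following generalizes the theorem of Schneider and Teitelbaum \cite{ST}.

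\begin{theorem}[\cite{KS2} Theorem C]
For every rigid analytic function $\Psi$ on $\wh A^r$, there is a unique continuous linear form $\mu_\Psi$ on the $\Sigma$-analytic functions on $\fo_\Sigma^r$ such that $\Psi(s)=\int x(s)\,d\mu_\Psi(x)$.
\end{theorem}

The uniqueness shows that $\mu_\Psi$ is functorial for $\fo_{(p)}$-linear maps, and that
\begin{equation}\label{eq: fourier}
\int\phi\,d\mu_{z_{i\sigma}\Psi}=\int\frac{\partial\phi}{\partial x_{i\sigma}}\,d\mu_\Psi,\qquad
\int\phi\,d\mu_{\partial\Psi/\partial z_{i\sigma}}=\int x_{i\sigma}\phi\,d\mu_\Psi.
\end{equation}
The torsion points of $\wh A^r$ correspond to the characters of finite order of $\fo_\Sigma^r$.

\subsection{The $p$-adic $L$-function}

We consider $\Cp^\times$-valued characters $\chi$ of the group of fractional ideals prime to $p$ such that
$$
\chi(\alpha\fo)=\chi_0(\alpha)^{-1}\prod_{\tau\in\Sigma^c}\tau(\alpha)^{\beta_\tau}\qquad(\alpha\in\fo_{(p)}^\times),
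$$
for a given $\Sigma$-analytic character $\chi_0$ of $\fo_\Sigma^\times$ and given integers $\beta_\tau\geq0$. For $x\in\fo_\Sigma^\times$, we write $x^\Sigma=\prod_{\sigma\in\Sigma}\sigma(x)$. The character $\bN^{n-1}$ is of this form, with $\chi_0(x)=(x^\Sigma)^{1-n}$ and $\beta_\tau=n-1$.

Let $k=\sum\beta_\tau$. For a section $s$ of $\Omega^d\otimes\cL^k$ on $\wh A$, write $\pair{s,\prod y_\tau^{\beta_\tau}}=\Psi\,dz$ and put
$$
\lambda_\chi(s)=\int_{\fo_\Sigma^\times}\frac{\chi_0(x)}{x^\Sigma}\,d\mu_\Psi(x).
$$
By \eqref{eq: linear}, we have
\begin{equation}\label{eq: homogeneous}
\lambda_\chi(\alpha^*s)=\chi(\alpha\fo)^{-1}\lambda_\chi(s)\qquad(\alpha\in\fo_{(p)}^\times).
\end{equation}
In particular, $\lambda_\chi$ is invariant under $\fo^\times$.

By a \emph{test function} on $A_M$, we mean a finitely supported function of sum zero on the torsion points of order prime to $p$. Let $\fa$ be a fractional ideal prime to $p$, and let $f$ be an $\fo^\times$-invariant test function on $A_\fa$ with $f(0)=0$. Its support does not meet the Stein space $\wh A$. Hence $\EK^k(f)$ restricts to a class in $H^{d-1}(\fo^\times,\Gamma(\wh A,\Omega^d\otimes\cL^k))$. Let $[\fo^\times]=[U]/[\fo^\times:U]$, where $[U]$ is the fundamental class of a torsion free subgroup of finite index.

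\begin{definition}
We define the \emph{$p$-adic Eisenstein-Kronecker number} by
$$
e^{(p)}(\chi,\fa,f)=\chi(\fa)^{-1}\pair{\lambda_\chi\EK^k(f),[\fo^\times]}.
$$
\end{definition}

By \eqref{eq: homogeneous}, it depends only on the isomorphism class of $(\fa,f)$.

Let $\fm=\sum m_\fb[\fb]$ be an element of the monoid algebra over $\Cp$ of the integral ideals prime to $p$. We put $f_\fm=\sum m_\fb1_{A_\fa[\fb]}$ and $\chi^{-1}(\fm)=\sum m_\fb\chi(\fb)^{-1}$. Let $I$ be the ideal defined by $\sum m_\fb=\sum m_\fb\bN\fb=0$. For $\fm\in I$, the function $f_\fm$ is a test function vanishing at $0$.

\begin{lemma}\label{lem: Lp}
Suppose that $\chi\neq1,\bN^{-1}$. There is a unique $L_{p,\Sigma}(\chi)\in\Cp$ such that
$$
\sum_\fa e^{(p)}(\chi,\fa,f_\fm)=\chi^{-1}(\fm)\,L_{p,\Sigma}(\chi)
$$
for all $\fm\in I$, where $\fa$ runs over representatives of the ideal classes.
\end{lemma}

\begin{proof}
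Denote the left hand side by $Z(\fm)$. The isogeny $A_\fa\to A_{\fa\fb^{-1}}$ is the identity on $\wh A$ and pulls $f_\fm$ back to $f_{[\fb]\fm}$. Hence \eqref{eq: functorial} gives $Z([\fb]\fm)=\chi(\fb)^{-1}Z(\fm)$. It follows that $\chi^{-1}(\fm')Z(\fm)=Z(\fm\fm')=\chi^{-1}(\fm)Z(\fm')$ for $\fm,\fm'\in I$. By our assumption, $\chi^{-1}$ does not vanish on $I$.
\end{proof}

We call $L_{p,\Sigma}$ the \emph{$p$-adic $L$-function} of $F$ for the type $\Sigma$.

\subsection{Interpolation property}

This subsection justifies the terminology and is not needed for the proof of the main theorem. Suppose that $\chi_0=\prod_{\sigma}\sigma^{\alpha_\sigma}$ with integers $\alpha_\sigma\geq1$. Then $\chi$ is an unramified algebraic Hecke character. We define $L_\alg(\chi)$ in the same way as $L_{p,\Sigma}(\chi)$, with $\lambda_\chi(s)$ replaced by the Taylor coefficient
$$
\lambda^\alg_\chi(s)=\Bigl(\prod_\sigma(\partial/\partial z_\sigma)^{\alpha_\sigma-1}\Psi\Bigr)(0).
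$$
In this definition, $\fa$ need not be prime to $p$.

\begin{proposition}
We have $L_{p,\Sigma}(\chi)=\prod_{v\in\Sigma_p}\bigl(1-\chi(v)^{-1}\bN v^{-1}\bigr)\,L_\alg(\chi)$.
\end{proposition}

\begin{proof}
Let $\fq$ be a product of distinct primes in $\Sigma_p$, and let $\varphi:A_\fa\to A_{\fa\fq^{-1}}$ be the natural isogeny. Its kernel lies in $\wh A$. Restricting $\mu_\Psi$ to $\fq\fo_\Sigma$ replaces $\Psi$ by its average over $\ker\varphi$. The functions $z_\sigma$ and $y_\tau$ descend through $\varphi$. Hence by \eqref{eq: fourier}, the integral of $\chi_0(x)/x^\Sigma$ over $\fq\fo_\Sigma$ is $\bN\fq^{-1}\lambda_\chi^\alg(\Tr_\varphi s)$. Since $\varphi_*f_\fm=f_\fm$, formula \eqref{eq: functorial} shows that integration over $\fq\fo_\Sigma$ contributes $\chi(\fq)^{-1}\bN\fq^{-1}L_\alg(\chi)$. The assertion follows by inclusion and exclusion.
\end{proof}

\begin{remark}
Suppose that $\Sigma$ is induced from a CM type. Then $\varprojlim\cL^k$ is the completed Poincar\'e bundle, and $\EK^k(f)$ is the class of \cite{KS1}, which is also determined by its residue. By \cite{KS1} \S\S3--4, the number $L_\alg(\chi)$ is the critical value $L(\chi,0)$, multiplied by factorials and by a ratio of periods. For $\beta=0$, the above construction is that of \cite{KS2}. For $d=1$, the class $\EK^k(f)$ is given by translates of the Kronecker theta function, and $e^{(p)}(\bN^{n-1},\fa,f)$ is a linear combination of the numbers $e^{(p)}_{-n,n}(z_0)$ of \cite{BKT}. As in \cite{BKT}, only the Euler factors at $\Sigma_p$ are modified.
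\end{remark}

\section{$p$-adic Borel classes}

In this section, we express a product of $p$-adic Borel classes in terms of the formal group $\wh A^n$. From now on we fix $n\geq2$, and we let
$$
G=\GL_n(\fo_{(p)}),\qquad g=nd,\qquad m=(n-1)d,\qquad q=g+m=(2n-1)d.
$$

\subsection{Review of the regulators}

Suppose we are given a resolution of a trivial module by modules over a group. Then a closed invariant element of degree $j$ defines a class in the $j$-th cohomology of the group, and this class is preserved by maps of resolutions. Both regulators arise in this way.

Let $\theta=h^{-1}dh$ be the Maurer-Cartan form of $\GL_r$, and let
$$
p_k=\frac{(k-1)!^2}{(2k-1)!}\tr(\theta^{2k-1}).
$$
This form is closed and bi-invariant, and it is zero if $r<k$. On $U(k)$, its class is $\pm(2\pi i)^k$ times the pull-back of the generator of $H^{2k-1}(S^{2k-1},\Z)$.

Let $\cH_r$ be the space of positive hermitian matrices of size $r$ modulo scalars. For $k\geq2$, the restriction of $(2\pi i)^{1-k}p_k$ to the hermitian matrices descends to a real invariant closed form $\omega_k$ on $\cH_r$. The form $\omega_n$ and the embedding $\iota_j$ define a class $c_{\iota_j}\in H^{2n-1}(\GL_r(\fo_{(p)}),\R)$.

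Let $\bG$ be the residue polydisc of the identity in $\GL_r$ over $\Cp$. Its de Rham complex is a resolution of $\Cp$, so $p_n$ defines a class in $H^{2n-1}(\bG(\Cp),\Cp)$. We pull it back by $\sigma\in J$ to the principal congruence subgroup of level $p$ of $\GL_r(\fo_{(p)})$. The result is invariant under conjugation, so it extends uniquely to a class $c_\sigma\in H^{2n-1}(\GL_r(\fo_{(p)}),\Cp)$. As in van Est's theorem, differentiation of cocycles at the identity recovers $\pm p_n$. Thus $\pm c_\sigma$ is the class defining the $p$-adic Borel regulator of Huber and Kings. By \cite{HK1} Theorem 1.3.2, this regulator is the Bloch-Kato logarithm of Soul\'e's \'etale regulator
$$
K_{2n-1}(F)\to H^1(F_v,\Q_p(n)),
$$
followed by $\sigma:F_v\to\Cp$. In other words, it is the syntomic regulator.

Let $\kappa_1,\dots,\kappa_d$ be a basis of $K_{2n-1}(\fo_{(p)})\otimes\Q=K_{2n-1}(F)\otimes\Q$. We define
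$$
R_\infty=\det\pair{c_{\iota_i},\kappa_j},\qquad R_{p,\Sigma}=\det\pair{c_{\sigma_i},\kappa_j}.
$$
By Borel \cite{Bo1}, \cite{Bo2}, the rank is indeed $d$, we have $R_\infty\neq0$, and $\zeta_F^*(1-n)/R_\infty$ is rational.

\begin{lemma}\label{lem: rational}
There exists $\bc\in H^q(G,\Q)$ such that
$$
c_{\iota_1}\cdots c_{\iota_d}=R_\infty\,\bc,\qquad c_{\sigma_1}\cdots c_{\sigma_d}=R_{p,\Sigma}\,\bc.
$$
\end{lemma}

\begin{proof}
The classes $c_{\iota_i}$ and $c_{\sigma_i}$ are compatible for varying $r$, and they are additive for block sums because $p_n$ is. Hence they are primitive classes of the stable general linear group. By the Milnor-Moore theorem, a primitive class is determined by its values on $K$-theory. Let $c_1,\dots,c_d$ be the rational primitive classes dual to the $\kappa_j$. They have odd degree, so we may take $\bc=c_1\cdots c_d$.
\end{proof}

\subsection{The Bochner-Martinelli cocycle}

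Let $W\subset\fo_\Sigma^n$ be the open and closed set of unimodular rows. The group $G$ acts on functions on $W$ by $(\gamma\phi)(x)=\phi(x\gamma)$. The complex $\Omega^\bullet(W)$ of $\Sigma$-analytic forms in the $dx_{i\sigma}$ is a resolution of the module $C^\lc(W)$ of locally constant functions.

For $\sigma\in\Sigma$ and $x\in W$, we let $\ell_\sigma(x)=x_{i\sigma}$, where $i$ is the largest index such that $|x_{i\sigma}|=1$. This function is locally linear and nowhere zero. We put
$$
u_\sigma(\gamma_0,\dots,\gamma_{n-1})=d\log(\gamma_0\ell_\sigma)\wedge\dots\wedge d\log(\gamma_{n-1}\ell_\sigma).
$$
The coboundary of this homogeneous cochain is $\bigwedge_{j=1}^nd\log(\gamma_j\ell_\sigma/\gamma_0\ell_\sigma)$. It vanishes, being locally an $n$-form pulled back from $\mathbb P^{n-1}$.

\begin{definition}
We let $u=u_{\sigma_1}\cdots u_{\sigma_d}\in H^m(G,\Omega^g(W))$.
\end{definition}

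\begin{lemma}\label{lem: BM}
The image of $u$ in $H^q(G,\Omega^\bullet(W))=H^q(G,C^\lc(W))$ is $\pm c_{\sigma_1}\cdots c_{\sigma_d}$, regarded as a class with values in the constant functions.
\end{lemma}

\begin{proof}
The values of $u_\sigma$ are closed forms. By multiplicativity, it is sufficient to show that $u_\sigma$ has image $\pm c_\sigma$ in $H^{2n-1}(G,C^\lc(W))$. We may restrict to the principal congruence subgroup of level $p$, which has finite index, and then to one residue class modulo $p$ in $W$. The map $x\mapsto(x_{i\sigma})_i$ sends this class into a residue polydisc $\bB$ of dimension $n$, and $\ell_\sigma=x\cdot v$ for a fixed column vector $v$. Thus $u_\sigma$ is the pull-back of the cocycle
$$
u_\bB=\bigwedge_{j=0}^{n-1}\vartheta_j,\qquad\vartheta_j=d\log(x\cdot\gamma_jv),
$$
of $\bG(\Cp)$ with values in $\Omega^n(\bB)$.

Let $Q\subset\bB\times\mathbb A^n$ be defined by $x\cdot w=1$, with the action $h(x,w)=(xh^{-1},hw)$. Since $Q\cong\bB\times\mathbb A^{n-1}$, the complex $\Omega^\bullet(Q)$ of analytic forms which are polynomial in $w$ is a resolution of $\Cp$. Let $\alpha=dx\cdot w$. Then $\alpha(d\alpha)^{n-1}$ is an invariant form of top degree. We compute its class in two ways.

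First, for $\gamma_0,\dots,\gamma_k\in\bG(\Cp)$, consider the family of affine simplices
$$
w=\sum_jt_j\frac{\gamma_jv}{x\cdot\gamma_jv},\qquad\sum_jt_j=1.
$$
By Stokes' formula for polynomials, integration over these simplices is a map of resolutions from $\Omega^\bullet(Q)$ to the total complex of $\mathrm{Map}(\bG(\Cp)^{\bullet+1},\Omega^\bullet(\bB))$. On a simplex, we have $\alpha=\sum t_j\vartheta_j$ and $d\alpha=\sum dt_j\,\vartheta_j$. Hence only $k=n-1$ contributes, and for this $k$ we have
$$
\alpha(d\alpha)^{n-1}=\pm(n-1)!\,dt_1\cdots dt_{n-1}\,\vartheta_0\cdots\vartheta_{n-1}.
$$
The simplex has volume $1/(n-1)!$. Thus the image of our form is $\pm u_\bB$.

Second, pull-back by an orbit map $\bG\to Q$ is a map of resolutions. After a linear change of coordinates, which acts trivially on Lie algebra cohomology, it sends $\alpha$ to $-\theta_{nn}$. On $U(n)$, the form $\theta_{nn}(d\theta_{nn})^{n-1}$ is the pull-back of a form on $S^{2n-1}$. The Hopf fibration shows that the integral of the latter is $\pm(2\pi i)^n$. Therefore $\theta_{nn}(d\theta_{nn})^{n-1}$ and $\pm p_n$ have the same class in $H^{2n-1}(\mathfrak{gl}_n,\Q)$. Our assertion follows.
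\end{proof}

\subsection{The Euler class of the formal group}

Let $\cD=\Gamma(\wh A^n,\Omega^g)$. If $\cO_0$ is the structure sheaf of the origin, then $R\Hom(\cO_0,\Omega^g)=\Cp[-g]$. The map $\cO\to\cO_0$ therefore defines the \emph{Euler class}
$$
\eu\in H^g(G,\cD).
$$
For sets of indices $I_1$ and $I_2$, we pair $\Psi\,dz_{I_1}$ with $\phi\,dx_{I_2}$ to obtain $\int\phi\,d\mu_\Psi$ if $I_1=I_2$, and $0$ otherwise. This pairing is $G$-invariant. We extend forms on $W$ by zero to $\fo_\Sigma^n$. Then $u$ may be regarded as a morphism $\cD\to\Cp[m]$ in the derived category of $G$-modules.

\begin{proposition}\label{pro: euler}
The class $\bc_p:=u\circ\eu\in H^q(G,\Cp)$ satisfies
$$
\bc_p=\pm\prod_{v\in\Sigma_p}(1-\bN v^{-n})\,R_{p,\Sigma}\,\bc.
$$
\end{proposition}

\begin{proof}
The functions $z_{i\sigma}$ define an \'etale map $\wh A^n\to\mathbb A^g$, whose zero locus is the discrete set $Z$ of torsion points. By the Koszul resolution, $R\Hom(\cO_Z,\Omega^g)$ is represented by the complex
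$$
\mathsf C^j=\Gamma(\wh A^n,\Omega^{g-j})\qquad(0\leq j\leq g),
$$
whose differential is contraction with $\sum z_{i\sigma}\partial/\partial z_{i\sigma}$. Its only cohomology is the space $\cO(Z)$ of functions on $Z$, in degree $g$. The map $\cO\to\cO_0$ factors through $\cO_Z$. Hence $\pm\eu$ is the image of the characteristic function $1_{\{0\}}\in\cO(Z)^G=H^g(G,\mathsf C^\bullet)$ under the projection $\mathsf C^\bullet\to\mathsf C^0=\cD$.

By \eqref{eq: fourier}, the contraction is adjoint to the de Rham differential. With the usual signs, we thus have a pairing of complexes
$$
\mathsf C^\bullet\otimes\Omega^\bullet(W)\to\Cp[-g],
$$
under which the projection $\mathsf C^\bullet\to\cD$ is adjoint to the inclusion $\Omega^g(W)[-g]\to\Omega^\bullet(W)$. It follows that $\pm\bc_p$ is obtained by pairing $1_{\{0\}}$ with the image of $u$ in $H^q(G,C^\lc(W))$. As a linear form on locally constant functions, $1_{\{0\}}$ takes the value $1$ on the trivial character of $\fo_\Sigma^n$ and $0$ on the other characters of finite order. Hence it is the Haar measure of mass one. The measure of $W$ is $\prod_{v\in\Sigma_p}(1-\bN v^{-n})$. We conclude by Lemmas \ref{lem: BM} and \ref{lem: rational}.
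\end{proof}

\section{The $p$-adic Beilinson formula}

In this section, we attach a number to a class in $H^q(G)$ by comparing a trivialization on an arithmetic group with trivializations at its cusps. We then calculate this number for $\bc_p$.

\subsection{Primitives and cusps}\label{ss: cusps}

Let $\Lambda$ be a field of characteristic zero, and let $c\in H^q(G,\Lambda)$. Choose a cone $\cC_c$ of $c:\Lambda[-q]\to\Lambda$. For any subgroup $H\subset G$, we have an exact sequence
$$
0\to H^{q-1}(H,\Lambda)\to H^{q-1}(H,\cC_c)\xrightarrow{\res}\Lambda\xrightarrow{c}H^q(H,\Lambda).
$$
An element of residue one is called a \emph{primitive} of $c$ on $H$. If $\cC_c$ is formed from a cocycle representing $c$, then a primitive is simply a cochain on $H$ with this coboundary, taken modulo coboundaries.

We fix a neat normal subgroup $\Gamma$ of finite index in $\SL_n(\fo)$, and an integer $a>1$ prime to $p$. A \emph{cusp} is a subspace $V\subset F^n$ of dimension $n-1$ or $1$. It is of the \emph{first kind} if $\dim V=n-1$, and of the \emph{second kind} otherwise. The second kind occurs only for $n\geq3$. For each cusp, we choose a decomposition $\fo^n=M_1\oplus M_2$ with $M_1=\fo^n\cap V$.

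Let $N_V\subset\Gamma$ be the subgroup acting trivially on $V$ and on $F^n/V$. It is a subgroup of finite index of $\Hom(M_2,M_1)\cong\Z^{2m}$. Let $U_V\subset\Gamma$ be the subgroup acting by scalars on $M_1$ and on $M_2$. Its action on $M_2$ identifies it with a torsion free subgroup of finite index of $\fo^\times$. We put
$$
S_V=N_V\rtimes U_V,\qquad i(S_V)=[\Hom(M_2,M_1):N_V]\,[\fo^\times:U_V].
$$
The complex orientation of $N_V\otimes\R$ and the orientation of $\fo^\times\otimes\R$ define a fundamental class $[S_V]$, of degree $2m+d-1=q-1$.

Let $t_V\in G$ be the identity on $M_1$ and multiplication by $a$ on $M_2$. Let $S_V^+$ be the group generated by $S_V$ and $t_V$. The subgroup $t_V^{-1}S_Vt_V=aN_V\rtimes U_V$ has index $a^{2m}$ in $S_V$. Since inner automorphisms act trivially on homology, we see that
\begin{equation}\label{eq: cap}
[S_V]=0\quad\text{in }H_{q-1}(S_V^+,\Q).
\end{equation}

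In what follows, $V$ runs over representatives of the $\Gamma$-orbits of cusps. The proof of the next theorem will be given in the appendix.

\begin{theorem}\label{thm: real}
There exist rational numbers $m_V$ with the following properties.
\begin{enumerate}
\item We have $\sum_Vm_V[S_V]=0$ in $H_{q-1}(\Gamma,\Q)$.
\item The sum of $m_V\,i(S_V)$, over the cusps of the first kind with $M_2$ in a given ideal class, is equal to $1$.
\item The class $R_\infty\bc$ has a primitive $b_V$ on each $S_V^+$. If it has a primitive $b$ on $\Gamma$, then $\sum_Vm_V\pair{b-b_V,[S_V]}=\pm\zeta_F^*(1-n)$.
\end{enumerate}
\end{theorem}

\begin{definition}
Suppose that $c\in H^q(G,\Lambda)$ has primitives $b$ on $\Gamma$ and $b_V$ on each $S_V^+$. We let
$$
\Phi(c)=\sum_Vm_V\pair{b-b_V,[S_V]}\in\Lambda.
$$
\end{definition}

This number is independent of $b$ by Theorem \ref{thm: real} (1), and of the $b_V$ by \eqref{eq: cap}. It is therefore independent of the cone as well. The description by cochains shows that $\Phi$ is linear and commutes with extension of $\Lambda$. Note that $\bc$ vanishes on each $S_V^+$, by Theorem \ref{thm: real} (3). Hence so does $\bc_p$.

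\subsection{Specialization to the cusps}

We next use the Eisenstein-Kronecker classes to construct primitives of $\bc_p$. Let $\cK=R\Hom(\cI_0,\Omega^g)$, formed on $\wh A^n$. This is a cone of $\eu:\Cp[-g]\to\cD$. We fix once and for all a morphism
$$
\cK\to\cC_{\bc_p}[m]
$$
in the derived category of $G$-modules which extends $u$ and preserves residues.

Let $M\subset F^n$ be a lattice prime to $p$, let $H$ be a group of automorphisms of $M$, and let $f$ be an $H$-invariant test function on $A_M$. Restricting $\EK^0(f)$ to $\wh A^n$ and applying the above morphism, we obtain a class
$$
b(f)\in H^{q-1}(H,\cC_{\bc_p}),\qquad\res b(f)=f(0).
$$
It is linear in $f$. Suppose that $\gamma\in G$ satisfies $\gamma M'\subset M$ and $\gamma H'\gamma^{-1}\subset H$ for a second pair $(M',H')$. Then \eqref{eq: functorial} gives
\begin{equation}\label{eq: conjugation}
b(\gamma^*f)=\gamma^*b(f),
\end{equation}
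where the right hand side is the conjugation map in group cohomology.

\begin{proposition}\label{pro: constant}
Let $V$ be a cusp and $\pi:A^n\to A_{M_2}$ the projection. Let $S=N\rtimes U_V$, where $N$ is a $U_V$-stable subgroup of finite index in $N_V$. Let $f$ be an $S$-invariant test function which vanishes on $\ker\pi$, and suppose that $\pi_*f$ is $\fo^\times$-invariant. If $V$ is of the second kind, then $\pair{b(f),[S]}=0$. If $V$ is of the first kind and $M_2\cong\fa$, then
$$
\pair{b(f),[S]}=\pm(n-1)!^{\,d}\,\Delta^{n-1}\,i(S)\;e^{(p)}(\bN^{n-1},\fa,\pi_*f).
$$
\end{proposition}

\begin{proof}
Let $D$ be the support of $f$. As $\pi(D)$ does not contain $0$, the set $\pi^{-1}\pi(D)$ does not meet $\wh A^n$. By Proposition \ref{pro: parabolic}, we have
$$
b(f)=\pm\,u(\xi\cdot\pi^*e)\in H^{q-1}(S,\Cp),
$$
where $e$ is the restriction to $\wh A_{M_2}$ of the Eisenstein-Kronecker class of $\pi_*f$. The class $e$ is inflated from a class in the cohomology of $U_V\cong\Z^{d-1}$, of degree $\dim A_{M_2}-1$. For a cusp of the second kind, this degree is $(n-1)d-1>d-1$. Hence $e=0$.

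Now let $V$ be of the first kind. By \eqref{eq: conjugation}, we may move the lattice by an element of $G$ and assume that $M_1\subset F^{n-1}$ and that $M_2$ is $\fa$ in the last coordinate. This does not change the orientation of $S$. An element of $N$ is then a vector $\nu=(\nu_i)\in\fa^{-1}M_1$. For $\rho\in J$, we denote by $\nu_{i\rho}\in H^1(N,\Cp)$ the homomorphism $\nu\mapsto\rho(\nu_i)$.

The class $e$ has values in $\mathcal M=\Gamma(\wh A,\Omega^d\otimes\cL^m)$, and it is of top degree for $U_V$. The product of $u$ and $\xi$ is a class in $H^{2m}(S,\mathcal M^\vee)$. Let $\lambda\in\mathcal M^\vee$ be the value on $[N]$ of its restriction to $N$. By the projection formula for $S\to U_V$, we have
\begin{equation}\label{eq: fubini}
\pair{b(f),[S]}=\pm\pair{\lambda e,[U_V]}.
\end{equation}

We calculate $\lambda$. By \eqref{eq: linear}, we have $\nu^*y_{i\tau}=y_{i\tau}+\tau(\nu_i)y_{n\tau}$ for $i<n$. The $y_{i\tau}$ for $i<n$ split \eqref{eq: relative} on $\wh A^n$. Thus the restriction of $\epsilon$ to $N$ and $\wh A^n$ is $\pm\sum\nu_{i\tau}\,y_{n\tau}\otimes\eta_{i\tau}^\vee$. Using \eqref{eq: trace}, we find that the restriction of $\xi$ is
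$$
\pm\frac{1}{\vol(M_1)}\prod_{i<n,\,\tau}\nu_{i\tau}\cdot\prod_\tau y_{n\tau}^{n-1}\cdot\prod_{i<n,\,\sigma}dz_{i\sigma}.
$$
Let $s\in\mathcal M$, and write $\pair{s,\prod y_\tau^{n-1}}=\Psi\,dz$. The distribution attached to $\pi^*\Psi$ is the image of $\mu_\Psi$ under $x\mapsto(0,\dots,0,x)$. Such a point lies in $W$ exactly when $x\in\fo_\Sigma^\times$. In a neighborhood of it, we have $\nu\ell_\sigma=x_{n\sigma}+\sum_i\sigma(\nu_i)x_{i\sigma}$. Hence the value of $u_\sigma(\nu^{(0)},\dots,\nu^{(n-1)})$ at this point is
$$
\pm\,\sigma\det\bigl(\nu_i^{(j)}-\nu_i^{(j-1)}\bigr)_{1\leq i,j<n}\cdot\sigma(x)^{-n}\,dx_{1\sigma}\cdots dx_{n\sigma}.
$$
The determinant is a cocycle representing $(n-1)!\,\nu_{1\sigma}\cdots\nu_{n-1,\sigma}$. Finally, we have
$$
\Bigl\langle\prod_{i<n,\,\rho\in J}\nu_{i\rho},[N]\Bigr\rangle=\pm\Delta^{n-1}\,[\fa^{-1}M_1:N]\;\bN\fa^{1-n}\vol(M_1).
$$
Combining these formulas, we obtain
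$$
\lambda(s)=\pm(n-1)!^{\,d}\,\Delta^{n-1}\,[\fa^{-1}M_1:N]\;\bN\fa^{1-n}\int_{\fo_\Sigma^\times}(x^\Sigma)^{-n}\,d\mu_\Psi.
$$
The integral is $\lambda_\chi(s)$ for $\chi=\bN^{n-1}$. Our assertion now follows from \eqref{eq: fubini}.
\end{proof}

A primitive requires $f(0)\neq0$, so the proposition does not apply to it directly. We remove the pole at the origin by means of $t_V$.

\begin{proposition}\label{pro: Phi}
The class $\bc_p$ vanishes on $\Gamma$, and we have
$$
\Phi(\bc_p)=\pm(n-1)!^{\,d}\,\Delta^{n-1}\,L_{p,\Sigma}(\bN^{n-1}).
$$
\end{proposition}

\begin{proof}
Let $f=a^{2g}1_{\{0\}}-1_{A^n[a]}$. This is a $\Gamma$-invariant test function with $f(0)=a^{2g}-1$. Hence $b(f)/f(0)$ is a primitive on $\Gamma$. For a cusp $V$, choose a primitive $b_V$ on $S_V^+$ and put
$$
\phi_V=\pair{b(f)-f(0)b_V,[S_V]},
$$
so that $\sum_Vm_V\phi_V=(a^{2g}-1)\Phi(\bc_p)$.

Let $t=t_V$ and $S=t^{-1}S_Vt$. Since $t\in S_V^+$, we have $t^*b_V=b_V$. By \eqref{eq: conjugation}, and since $[S_V:S]=a^{2m}$, we obtain
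$$
\pair{b(t^*f)-f(0)b_V,[S]}=\phi_V,\qquad\pair{b(f)-f(0)b_V,[S]}=a^{2m}\phi_V.
$$
Therefore $(1-a^{2m})\phi_V=\pair{b(t^*f-f),[S]}$. The function $t^*f-f$ vanishes on $\ker\pi$, where $t$ is the identity. Thus Proposition \ref{pro: constant} applies, and the cusps of the second kind contribute nothing. For a cusp of the first kind, we have $i(S)=a^{2m}i(S_V)$ and
$$
\pi_*(t^*f-f)=a^{2m}f_\fm,\qquad\fm=([a\fo]-1)(a^{2d}-[a\fo])\in I.
$$
Summing over $V$ with Theorem \ref{thm: real} (2) and Lemma \ref{lem: Lp}, we find that
$$
(1-a^{2m})(a^{2g}-1)\Phi(\bc_p)=\pm(n-1)!^{\,d}\,\Delta^{n-1}\,a^{4m}\chi^{-1}(\fm)\,L_{p,\Sigma}(\chi)
$$
for $\chi=\bN^{n-1}$. It remains to note that
$$
a^{4m}\chi^{-1}(\fm)=a^{4m}(a^{-2m}-1)(a^{2d}-a^{-2m})=(1-a^{2m})(a^{2g}-1).\qedhere
$$
\end{proof}

\subsection{The main theorem}

We now combine the real and the $p$-adic calculations.

\begin{theorem}\label{thm: main}
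Let $F$ be a totally imaginary field of degree $2d$, let $p$ be a prime, and let $\Sigma$ be admissible. Then for every $n\geq2$, we have
$$
L_{p,\Sigma}(\bN^{n-1})=\pm\,\frac{\prod_{v\in\Sigma_p}(1-\bN v^{-n})}{(n-1)!^{\,d}\,\Delta^{n-1}}\cdot\frac{\zeta_F^*(1-n)}{R_\infty}\cdot R_{p,\Sigma},
$$
with a sign depending only on $n$ and $d$.
\end{theorem}

\begin{proof}
Suppose first that $\bc$ vanishes on $\Gamma$. Then $\Phi(\bc)$ is a rational number, and it equals $\pm\zeta_F^*(1-n)/R_\infty$ by Theorem \ref{thm: real} (3). We apply $\Phi$ to the identity of Proposition \ref{pro: euler} and use Proposition \ref{pro: Phi}.

Suppose next that $\bc$ does not vanish on $\Gamma$. Since $\bc_p$ does, Proposition \ref{pro: euler} shows that $R_{p,\Sigma}=0$ and $\bc_p=0$. Then $L_{p,\Sigma}(\bN^{n-1})=0$ by Proposition \ref{pro: Phi}, and both sides are zero.
\end{proof}

Schneider \cite{Sch} made a conjecture which, by duality, predicts that the regulator
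\begin{equation}\label{eq: loc}
K_{2n-1}(F)\otimes\Q_p\to\bigoplus_{v\mid p}H^1(F_v,\Q_p(n))
\end{equation}
is injective. Our theorem gives an analytic criterion for this.

\begin{corollary}\label{cor: nonzero}
If $L_{p,\Sigma}(\bN^{n-1})\neq0$, then \eqref{eq: loc} is injective. If $F$ is a CM field and $\Sigma$ is a CM type, then the converse holds, and $L_{p,\Sigma}(\bN^{n-1})\neq0$ for all but finitely many $n$.
\end{corollary}

\begin{proof}
The first assertion holds because $R_{p,\Sigma}$ is a maximal minor of \eqref{eq: loc}. Suppose that $F$ is a CM field. Complex conjugation multiplies $\omega_n$ by $(-1)^{n-1}$. Since $R_\infty\neq0$, it acts on $K_{2n-1}(F)\otimes\Q$ by the same scalar. Hence the rows indexed by $\Sigma^c$ agree up to sign with those indexed by $\Sigma$, which gives the converse.

By Soul\'e \cite{So}, the source of \eqref{eq: loc} is $H^1(\fo[1/p],\Q_p(n))$. A non-zero element of the kernel restricts to a non-zero equivariant homomorphism from the unramified Iwasawa module of $F(\mu_{p^\infty})$ to $\Q_p(n)$. This module is finite dimensional after inverting $p$, by Iwasawa's theorem. Thus only finitely many $n$ can occur.
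\end{proof}

\appendix

\section{The real volume formula}

In this appendix, we prove Theorem \ref{thm: real}. We keep the notation of \S\ref{ss: cusps}. The role of the Eisenstein-Kronecker class will be played by a differential form.

\subsection{Invariant forms at the boundary}

Let $\ol\cH$ be the Borel-Serre bordification \cite{BS} of $\cH_n^d$. It is a contractible manifold with corners on which $\GL_n(F)$ acts, and $\Gamma\backslash\ol\cH$ is compact. Its open faces $\cF_V$ of codimension one are indexed by the non-zero proper subspaces $V\subset F^n$. If $\dim V=e$, then
$$
\cF_V\cong\C^{e(n-e)d}\times\R^{d-1}\times\cH_e^d\times\cH_{n-e}^d.
$$
We denote by $\omega_{k,j}$ the form $\omega_k$ on the $j$-th factor of $\cH_n^d$.

\begin{lemma}\label{lem: boundary}
For $k\geq2$, the form $\omega_{k,j}$ extends smoothly to $\ol\cH$. Its pull-back to $\cF_V$ is the sum of the pull-backs of the forms $\omega_{k,j}$ of $\cH_e^d$ and $\cH_{n-e}^d$.
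\end{lemma}

\begin{proof}
By invariance, it is sufficient to consider the corner attached to the upper triangular matrices. Write the $j$-th component of a point as $h=\gamma\gamma^*$, with $\gamma=\nu\,\mathrm{diag}(a_1,\dots,a_n)$, where $\nu$ is upper unipotent and $a_i>0$. We have $a_{i+1}/a_i=t_ib_i$, where $t_1,\dots,t_{n-1}\geq0$ are the normal coordinates of the corner and the $b_i$ are smooth and positive.

The form $h^{-1}dh$ is conjugate to $\Theta=\gamma^{-1}d\gamma+(\gamma^{-1}d\gamma)^*$. The diagonal entries of $\Theta$ are $2\,d\log a_i$. For $i<l$, the entries $\Theta_{il}$ and $\Theta_{li}$ are smooth forms multiplied by $t_i\cdots t_{l-1}$. Let $\Theta_{[i,l]}$ be the sum of the monomials in $\tr\Theta^{2k-1}$ with smallest index $i$ and largest index $l$. The indices of a monomial form a closed path. Hence its off-diagonal entries contribute the factor $(t_i\cdots t_{l-1})^2$.

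For a scalar $1$-form $\phi$, we have $(\Theta+\phi)^2=\Theta^2$ and $\tr\Theta^{2k-2}=0$. Thus $\tr(\Theta+\phi)^{2k-1}=\tr\Theta^{2k-1}$. The same holds for principal blocks of $\Theta$, and hence for $\Theta_{[i,l]}$ by inclusion and exclusion. We take $\phi=-2\,d\log a_i$. Then the only singular terms left in the block are $d\log t_i,\dots,d\log t_{l-1}$, and each occurs at most once in a non-zero product. Therefore $\Theta_{[i,l]}$ is a smooth form multiplied by $t_i\cdots t_{l-1}$. On the face $t_e=0$, only the terms with $l\leq e$ or $i>e$ remain. This gives both assertions.
\end{proof}

We let
$$
\omega=\bigwedge_j\omega_{n,j},\qquad\omega'=\bigwedge_j\bigwedge_{k=2}^{n-1}\omega_{k,j}.
$$
The form $\omega$ represents $R_\infty\bc$. Recall that $\omega_k=0$ on $\cH_r$ if $r<k$. By the lemma, $\omega$ pulls back to zero on every face, and $\omega'$ pulls back to zero on $\cF_V$ unless $V$ is a cusp. For a cusp, $\omega'|_{\cF_V}$ is the pull-back of the corresponding form on $\cH_{n-1}^d$, which has top degree.

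\subsection{Volumes}

We give $\cH_r^d$ the volume form $\bigwedge_j\bigwedge_{k=2}^r\omega_{k,j}$. For a lattice $M$ of rank $r$ and a neat subgroup $\Gamma'$ of finite index in $\SL(M)$, we let
$$
v_r=\vol(\Gamma'\backslash\cH_r^d)/[\SL(M):\Gamma'].
$$

\begin{lemma}\label{lem: volume}
We have $v_r=\prod_{k=2}^r|\zeta_F^*(1-k)|$. In particular, $v_r$ is independent of $M$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a generator over $\Z$ of the invariant forms of top degree on $\SL_r$, and let $D_F$ be the discriminant. The Tamagawa number of $\SL_r$ is one \cite{We}. Hence the covolume of $\SL(M)$ in $\SL_r(\C)^d$, for the measure $|\varpi\wedge\ol\varpi|$ on each factor, is
$$
|D_F|^{(r^2-1)/2}\prod_{k=2}^r\zeta_F(k)=\prod_{k=2}^r|D_F|^{k-1/2}\zeta_F(k).
$$
With respect to $\mathfrak{sl}_r(\C)=\mathfrak{su}_r\oplus i\,\mathfrak{su}_r$, this measure is $2^{r^2-1}$ times the product of the measures $|\varpi|$ on the two summands. The volume of $SU(r)$ for $|\varpi|$ is $\prod_k(2\pi)^k/(k-1)!$, and $p_2\cdots p_r=\pm\prod_k(k-1)!\;\varpi$ (see \cite{HS}). The derivative of $\gamma\mapsto\gamma\gamma^*$ on $i\,\mathfrak{su}_r$ is multiplication by $2$. Thus our volume form on $\cH_r$ is $2^{r^2-1}\prod_k(2\pi)^{1-k}(k-1)!\;|\varpi|$. It follows that
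$$
v_r=\prod_{k=2}^r|D_F|^{k-1/2}\Bigl(\frac{(k-1)!^2}{(2\pi)^{2k-1}}\Bigr)^d\zeta_F(k).
$$
By the functional equation, the $k$-th factor is $(-1)^{(k-1)d}\zeta_F^*(1-k)$.
\end{proof}

\subsection{The relation among the cusps}

Let $V$ be a cusp, with stabilizer $\Gamma_V$ in $\Gamma$. Let $M'=M_1$ if $V$ is of the first kind and $M'=M_2$ otherwise, and let $\Gamma'=\Gamma\cap\SL(M')$. Then $S_V\rtimes\Gamma'$ has finite index in $\Gamma_V$, and
\begin{equation}\label{eq: fibration}
(S_V\rtimes\Gamma')\backslash\cF_V\to\Gamma'\backslash\cH_{n-1}^d
\end{equation}
is a fibration whose fiber is a compact classifying space of $S_V$.

We orient $\ol\cH$ by $\omega\wedge\omega'$ and the base by $\omega'$. This orients the fiber. For the cusps of the first kind, the resulting fundamental class is $\varepsilon[S_V]$ with a sign $\varepsilon$ depending only on $n$ and $d$. Indeed, both orientations are defined over $F\otimes\R=\C^d$ and are preserved by $\SL_n(F)$, which permutes these cusps transitively. For any cusp, we write the class of the fiber as $\varepsilon\varepsilon_V[S_V]$, and we let
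$$
m_V=\varepsilon_V\,\frac{[\SL(M'):\Gamma']}{[\Gamma_V:S_V\rtimes\Gamma']\,[\SL_n(\fo):\Gamma]}.
$$

\begin{proof}[Proof of Theorem \ref{thm: real}]
Let $\psi$ be a smooth $\Gamma$-invariant $(q-1)$-form on $\ol\cH$ such that $d\psi=\varrho\,\omega$ for a constant $\varrho$. Its pull-back to each face is closed. We apply Stokes' formula to $\psi\wedge\omega'$ on $\Gamma\backslash\ol\cH$. By Lemma \ref{lem: boundary}, only the cusps contribute. Integrating along the fibers of \eqref{eq: fibration}, we obtain
\begin{equation}\label{eq: stokes}
\varrho\,v_n=\pm\,v_{n-1}\sum_Vm_V\pair{\psi|_{\cF_V},[S_V]}.
\end{equation}
Every class in $H^{q-1}(\Gamma,\R)$ is represented by such a form with $\varrho=0$. This proves (1).

For (3), we use the cone of the map $\R[-q]\to\Omega^\bullet(\ol\cH)$ defined by $\omega$. A primitive $b$ on $\Gamma$ is then given by a form $\psi$ with $\varrho=1$. The face $\cF_V$ is contractible and stable under $S_V^+$, so pull-back to it is a quasi-isomorphism of complexes of $S_V^+$-modules. Since $\omega$ pulls back to zero, the zero form on $\cF_V$ defines a primitive $b_V$ on $S_V^+$. On $S_V$, the difference $b-b_V$ is the class of $\psi|_{\cF_V}$. Hence (3) follows from \eqref{eq: stokes} and Lemma \ref{lem: volume}.

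For (2), recall that the class of $M_2$ classifies the $\SL_n(\fo)$-orbits of cusps of the first kind. Let $P_V$ be the stabilizer of $V$ in $\SL_n(\fo)$. It is an extension of $\fo^\times$ by $\Hom(M_2,M_1)\rtimes\SL(M_1)$. Thus $[P_V:S_V\rtimes\Gamma']=i(S_V)\,[\SL(M_1):\Gamma']$, and we have
$$
m_V\,i(S_V)=[P_V:\Gamma_V]/[\SL_n(\fo):\Gamma].
$$
This is the reciprocal of the number of $\Gamma$-orbits in the $\SL_n(\fo)$-orbit of $V$, which proves (2).
\end{proof}

\end{document}
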